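\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Rad}{\mathcal{R}}
\newcommand{\F}{\mathcal{F}}

\title{The longest edge of the optimal matching with distance squared cost on the flat torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the length of the longest edge in the quadratic optimal matching of random points on the flat torus. In dimension two the error is of the order of the spacing of the points, and in higher dimensions it is a constant factor.
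\end{abstract}

\section{Introduction}
Let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent uniform points of $\R^d/\Z^d$. Transport $\frac1n\sum\delta_{X_i}$ optimally, for the cost $\dist^2$, either to Lebesgue measure (the \emph{semi-discrete} case, $\kappa=1$) or to $\frac1n\sum\delta_{Y_i}$ (the \emph{bipartite} case, $\kappa=2$). Let $M_n$ be the largest value of $\dist(x,y)$ on the support of the optimal plan. For $\kappa=2$ this is the longest edge of the optimal matching. We prove two theorems, both valid for $\kappa=1$ and $\kappa=2$.

\begin{thm}\label{thm: main}
Let $d=2$. There is a constant $C$ such that for all $n\geq3$,
\[
\E\left|\sqrt n\,M_n-\sqrt{\frac{\kappa}{4\pi}}\left(\log n-\frac12\log\log n\right)\right|\leq C.
\]
\end{thm}

\begin{thm}\label{thm: main 2}
Let $d\geq3$, and let $D_n$ be the largest distance travelled by the mass at $X_1$. There are $c,C>0$ depending only on $d$ such that
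\[
\P\left(n^{1/d}D_n>t\right)\leq Ce^{-ct^d}\qquad\text{for all }n\geq 1,\ t>0,
\]
and such that, with probability tending to one,
\[
c\left(\frac{\log n}{n}\right)^{1/d}\leq M_n\leq C\left(\frac{\log n}{n}\right)^{1/d}.
\]
\end{thm}

These decide whether the quadratic optimizer also solves the min-max problem up to a constant factor.

\begin{cor}\label{cor: main}
Let $M_n^\infty$ be the $W_\infty$ distance between the two measures, that is, the least possible length of the longest edge of a coupling. With probability tending to one, $M_n\leq CM_n^\infty$ if $d\geq3$, whereas $M_n\geq c(\log n)^{1/4}M_n^\infty$ if $d=2$.
\end{cor}

The order of the mean cost in the plane was found by Ajtai, Koml\'os and Tusn\'ady \cite{AKT}. Its leading constant was predicted in \cite{CLPS} by linearizing the Monge--Amp\`ere equation, and proved in \cite{AST}; see \cite{GHO2,AGGT,FM} for recent developments. The order of $M_n^\infty$ is due to Leighton and Shor \cite{LS} and Shor and Yukich \cite{SY}; see \cite{COPW} for its leading term in the plane.

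Much less was known about $M_n$. The closest results are those of Goldman, Huesmann and Otto \cite{GHO} and Goldman and Huesmann \cite{GH}, for $\kappa=1$. They approximate the displacement near a given point by the solution of the linearized equation, with an error having moments of all orders, and identify the Gaussian limit of its averages. This gives $M_n\leq n^{-1/d+o(1)}$. Their theory needs one marginal to be constant, and \cite{GHO2} records the bipartite case as out of its reach. For $\kappa=2$, Clozeau and Mattesini \cite{CM} approximate the plan in an averaged sense. To our knowledge the order of $M_n$ had not been determined in either case for any $d\geq2$. We do not obtain a limit law for $d=2$, or the constant for $d\geq3$. The exponent $t^d$ is best possible: for $\kappa=2$ and $t\leq n^{1/d}/4$, there is no $Y_j$ within $tn^{-1/d}$ of $X_1$ with probability at least $e^{-Ct^d}$.

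Our starting point is the argument of Kitagawa and Warren \cite[Sections 5 and 7]{KW}. Monotonicity turns an integral bound on the displacement into a pointwise one (see also \cite{BJR}), and this keeps the transport in a region where elliptic estimates apply, throughout a continuity argument. We run this argument with the length scale as the parameter, using harmonic approximation in the manner of \cite{GO,GHO,KO}.

Two further ideas are needed. First, between two atomic measures the average displacement can differ from the average gradient of the potential by the spacing of the points, as it does for two slightly shifted lattices. We call this \emph{pinning}. Summed over all scales, such errors would be as large as the main term of Theorem~\ref{thm: main}. We exclude them by comparing two perturbations of the sample which have the same law. Second, we replace the longest edge by a partition function. It is compared with a Gaussian one at bounded cost by Lindeberg's method, as in \cite{Cha}, and the linearization error is estimated under its Gibbs measure. The Gaussian calculation follows Bramson \cite{Bra}, Bramson and Zeitouni \cite{BZ}, and Mallein \cite{Mal}. The $\log\log n$ term is the one Mallein found for planar branching Brownian motion.

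Section~\ref{sec: setup} fixes the setting, and Section~\ref{sec: gauss} treats the Gaussian maximum. Section~\ref{sec: gradient} contains the deterministic gradient estimate, and Section~\ref{sec: pin} rules out pinning. Section~\ref{sec: lin} combines these into a pointwise linearization. Section~\ref{sec: comp} estimates the partition function, and Section~\ref{sec: proof} proves the results above.

\medskip
\textbf{Notation:} Constants $c,C>0$ depend only on $d$ and on any fixed parameters named in a statement. We write $\langle z\rangle=(1+|z|^2)^{1/2}$ and fix $a=1/40$.

\medskip
\begin{tabular}{lll}
Notation & Meaning & Location\\
\hline
$L,\T,\mu,\nu,\gamma,M$ & rescaled problem & Section~\ref{sub: pot}\\
$\psi,u,v$ & potentials and displacement & Section~\ref{sub: pot}\\
$\Rad,r_0$ & admissible radii & Section~\ref{sub: field}\\
$K_r,h_r^\mu,h_r^\nu,\Gamma$ & linear field and its covariance & Section~\ref{sub: field}\\
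$r$-regular, $\delta$-uniform & closeness to Lebesgue measure & Section~\ref{sub: reg}\\
pinned, $r$-good & & Definition~\ref{def: good}\\
$\E^p,\P^p$ & law tilted by a weight $p$ & Section~\ref{sec: lin}\\
$H_i,F_\tau,p_i$ & energy, free energy, Gibbs weights & \eqref{eq: F}
\end{tabular}

\section{Setting of the problem}\label{sec: setup}
\subsection{Plans and potentials}\label{sub: pot}
We may assume that $n$ is large. Dilate by $L=n^{1/d}$ and put $\T=\R^d/L\Z^d$, keeping the names of the points. Let $\mu=\sum\delta_{X_i}$, let $\nu$ be Lebesgue measure or $\sum\delta_{Y_i}$, and let $M=LM_n$. Measures and functions on $\T$ are identified with periodic ones on $\R^d$. In estimates for periodic functions, $|x|$ is the distance from $x$ to $L\Z^d$.

Lift the optimal plan along minimizing geodesics to a coupling $\gamma$ of $\mu$ and $\nu$ on $\R^d\times\R^d$. Kantorovich duality provides periodic Lipschitz functions $u,u^c$ with
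\begin{equation}\label{eq: dual}
u(x)=\sup_{y\in\R^d}\left(-\tfrac12|x-y|^2-u^c(y)\right),
\end{equation}
the supremum being attained at $y$ whenever $(x,y)$ is in the support of $\gamma$. We fix a measurable choice of $(\gamma,u)$. The function $\psi=u+|x|^2/2$ is convex. Writing $\partial u(x)=\partial\psi(x)-x$ and $v=y-x$, we have $v\in\partial u(x)$ on the support of $\gamma$. An inequality involving $\partial u(x)$ is meant for all of its elements.

\subsection{The linear field}\label{sub: field}
A \emph{dyadic length} is a number $\ell=2^jL$, $j\in\Z$, and a \emph{dyadic cube} is a set $\ell(z+[0,1)^d)$, $z\in\Z^d$. Let $\Rad$ be the set of dyadic lengths in $[1,L]$, and let $r_0\in[1,2)$ be the smallest.

Fix a smooth radial probability density $\eta$ supported in $B_1$, and put $\eta_r=r^{-d}\eta(\cdot/r)$. Let $K_r$ be the gradient of a periodic function whose Laplacian is the periodization of $\eta_r$, minus $L^{-d}$. With convolution on $\T$, set
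\[
h_r^\mu=K_r*\mu,\qquad h_r^\nu=K_r*\nu .
\]
We omit the subscript when $r=r_0$. Since $\int_\T K_r=0$, these fields are centered, and $h^\nu_r=0$ when $\kappa=1$.

For $r\in\Rad$, $K_r$ is the periodization of $\sum_{R\in\Rad,\,R\geq r}k_R$, where
\begin{equation}\label{eq: pieces}
k_R\text{ is supported in }B_{dR},\qquad |\nabla^ik_R|\leq CR^{1-d-i}\quad(i=0,1,2).
\end{equation}
Indeed, for $R<L$ take the Newtonian field of $\eta_R-\eta_{2R}$, which vanishes outside $B_{2R}$. For $k_L$ take $K_L$ times a cutoff at scale $L$ whose translates by $L\Z^d$ sum to one. In particular,
\begin{equation}\label{eq: kernel}
|\nabla^iK_r(x)|\leq C(r+|x|)^{1-d-i}\qquad(i=0,1).
\end{equation}

For $d=2$, the covariance of $h^\mu$ is $\Gamma(x)=\int_\T K(x+z)\otimes K(z)\,dz$, and
\begin{equation}\label{eq: cov}
\Gamma(x)=\frac1{4\pi}\log\frac{L}{1+|x|}\,I+O(1),\qquad|\nabla\Gamma(x)|\leq C(1+|x|)^{-1/2}.
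\end{equation}
The second bound follows from \eqref{eq: kernel}. For the first, the region $|z|\leq2(1+|x|)$ contributes $O(1)$. Outside it, replacing $K(x+z)$ by $K(z)$ costs $O(1)$. It remains to integrate $K\otimes K$, using $K(z)=z/(2\pi|z|^2)+O(1/L)$ for $2\leq|z|\leq L/2$.

\subsection{Regular points}\label{sub: reg}
\begin{defin}
Let $r\in\Rad$ and $z\in\R^d$. For a dyadic cube $Q$ of side $\ell$ put
\[
\delta_Q=r\left(\frac{\ell+\dist(z,Q)}{r}\right)^{a/6},
\]
and call $Q$ \emph{large} if $\ell\geq\delta_Q$. We say $\mu$ is \emph{$r$-regular at $z$} if every large cube satisfies
\begin{equation}\label{eq: count}
\big|\mu(Q)-|Q|\big|\leq\delta_Q\ell^{d-1}.
\end{equation}
\end{defin}
A large cube has $\ell\geq r$, and for such a cube \eqref{eq: count} gives $\mu(Q)\leq2|Q|$.

\begin{defin}
Write $f^\delta(x)=\sup_{B_\delta(x)}|f|$. A measure $\mu$ is \emph{$\delta$-uniform} on a ball $B$ if, for all Lipschitz $\zeta$ supported in $B$,
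\[
\left|\int\zeta\,d\mu-\int\zeta\,dx\right|\leq\delta\int|\nabla\zeta|^\delta\,dx .
\]
\end{defin}
Testing with bump functions shows that, when $B_{2\rho}(x)\subset B$,
\begin{equation}\label{eq: mass}
\mu(B_\rho(x))\leq C\rho^d\ \text{ if }\rho\geq\delta,\qquad \mu(B_\rho(x))\geq c\rho^d\ \text{ if }\rho\geq C\delta .
\end{equation}
Since $|f(z)|$ is at most the mean of $f^\delta$ on $B_\delta(z)$, Fubini's theorem then gives
\begin{equation}\label{eq: sampling}
\int_A|f|\,d\mu\leq C\int_{A+B_\delta}f^\delta\,dx\qquad\text{if }A+B_{3\delta}\subset B.
\end{equation}

\begin{lemma}\label{lem: uniform}
If $\mu$ is $r$-regular at $z$ and $R\geq r$, then $\mu$ is $\delta(R)$-uniform on $B_R(z)$, where $\delta(R)=Cr(R/r)^{a/3}$. In particular $\mu(B_R(z))\leq CR^d$, and $\mu(B_{C_1r}(z))>0$ for a constant $C_1\geq2$.
\end{lemma}
\begin{proof}
Let $\zeta_\ell$ be obtained by averaging $\zeta$ on each dyadic cube of side $\ell$. Choose dyadic lengths $\ell_0\leq\ell_1$, comparable to $r(R/r)^{a/6}$ and $R$ respectively, so that all cubes occurring in
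\[
\zeta=(\zeta-\zeta_{\ell_0})+\sum_{\ell_0\leq\ell<\ell_1}(\zeta_\ell-\zeta_{2\ell})+\zeta_{\ell_1}
\]
have $\delta_Q\leq\ell_0$. Integrate against $\mu-dx$. As $\mu(Q)\leq2|Q|$, the first term gives at most $C\ell_0\int|\nabla\zeta|^{C\ell_0}$. Each other term is constant on the cubes of some side $\ell$, and has $L^1$ norm at most $C\ell\int|\nabla\zeta|$ by Poincar\'e's inequality. By \eqref{eq: count} it gives at most $C\ell_0\int|\nabla\zeta|$. There are at most $C\log(2R/r)\leq C(R/r)^{a/6}$ terms. The last assertions follow from \eqref{eq: mass}.
\end{proof}

\section{Calculation of the Gaussian maximum}\label{sec: gauss}
We first record some elementary formulas. Suppose that $V_i:\R^2\to\R$ and $\Phi:\R\to\R$ have uniformly bounded derivatives of orders one to three. Put $F(z)=\log\sum_ie^{V_i(z_i)}$, $p_i=e^{V_i(z_i)-F}$ and $f=\Phi(F)$. Differentiation and H\"older's inequality give
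\begin{equation}\label{eq: gibbs}
\begin{gathered}
|\partial_i\partial_jf|\leq C(p_i1_{i=j}+p_ip_j),\qquad|D^3f[\xi,\xi,\xi]|\leq C\sum_ip_i|\xi_i|^3,\\
|\log p_i(z)-\log p_i(z')|\leq C\sup_j|z_j-z'_j|.
\end{gathered}
\end{equation}
If $G^s$ are centered Gaussian vectors whose covariance $\Sigma^s$ is $C^1$ in $s$, then
\begin{equation}\label{eq: interp}
\frac d{ds}\E f(G^s)=\frac12\sum_{i,j}\partial_s\Sigma^s_{ij}:\E\,\partial_i\partial_jf(G^s).
\end{equation}
In particular, a bounded change in all covariances changes $\E f$ by a bounded amount.

We use the classical ballot estimates. Let $S_j$ be a random walk with standard Gaussian steps, and $\varphi^t_j=\min(j,t-j)^{1/3}$. For $t\geq1$ and $y,z\geq0$,
\begin{align}
\P\big(S_j\leq y+\varphi_j^t\ \forall j\leq t,\ y-S_t\in[z,z+1]\big)&\leq C(1+y)(1+z)t^{-3/2},\label{eq: B1}\\
\P\big(S_j\leq1-\varphi^t_j\ \forall j\leq t,\ S_t\geq0\big)&\geq ct^{-3/2}.\label{eq: B2}
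\end{align}
For Brownian motion, with any fixed multiple of $\varphi^t$, see \cite{Bra} and \cite[Section 2]{Mal}. The lower bound passes directly to the walk. So does the upper bound, because the bridges between integer times are independent of the walk, and with probability at least $1/2$ the $j$th one stays below $C+\varphi^t_j$ for every $j$.

\begin{prop}\label{prop: gauss}
Let $N=2^k$, and let $g$ be a centered $\R^2$-valued Gaussian field on $(\Z/N\Z)^2$ with
\[
\left|\Cov(g(x),g(x'))-\log_2\frac N{1+|x-x'|}\,I\right|\leq A .
\]
Put $c_*=2\sqrt{\log2}$ and $m_k=c_*k-(\log k)/c_*$. Then for $\tau\geq2$,
\[
\E\Big|\log\sum_xe^{\tau|g(x)|}-\tau m_k\Big|\leq C(A,\tau).
\]
\end{prop}
\begin{proof}
Write $m=m_k$, $\varphi_j=\varphi_j^k$ and $\beta=m/k\in[1.4,c_*]$. For $1\leq t\leq k$,
\begin{equation}\label{eq: speed}
ck^{t/k}\leq4^te^{-\beta^2t/2}\leq k^{t/k}\leq Ct.
\end{equation}
We shall \emph{tilt}: the law of $(S_j-\beta j)_{j\leq t}$ has density $e^{-\beta S_t-\beta^2t/2}$ with respect to that of $(S_j)_{j\le t}$. Let $W_j$ be a planar walk with standard Gaussian steps.

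\emph{Upper bound on a tree.} Let $y\geq1$, $z\geq 0$ and $b_j=\beta j+y+\varphi_j$. Note that $\varphi_j\leq\varphi_t+\varphi^t_j$ for $j\leq t$. Tilt, split according to the integer part $l\geq0$ of $S_t-b_t+z$, and use \eqref{eq: B1} with $y+\varphi_t+l+1$ in place of $y$. By \eqref{eq: speed},
\[
4^t\,\P(S_j\leq b_j\ \forall j<t,\ S_t\geq b_t-z)\leq Ct^{-1/2}(1+z)(y+\varphi_t)e^{-\beta(y+\varphi_t-z)} .
\]
If $|W_t|\geq b_t-z$, then $e\cdot W_t\geq b_t-z-1$ for one of $C\sqrt{b_t}\leq C\sqrt{ty}$ equally spaced unit vectors $e$. Hence
\begin{equation}\label{eq: first}
4^t\,\P(|W_j|\leq b_j\ \forall j<t,\ |W_t|\geq b_t-z)\leq C(1+z)(y+\varphi_t)^2e^{-\beta(y+\varphi_t-z)} .
\end{equation}
Let $W_j(x)$ be the planar branching random walk on the tree of dyadic subsquares of $[0,N)^2$, and $Z=\sum_xe^{\tau(|W_k(x)|-m)}$. Summing \eqref{eq: first} over $t$ with $z=0$, some particle crosses the barrier $b_j$ with probability at most $Ce^{-y/2}$. Summing over $z$ with $t=k$, and using $\tau>c_*$, the expectation of $Z$ on the complementary event is at most $Ce^{\tau y}$. Thus $\P(Z>e^{(\tau+1)y})\leq Ce^{-y/2}$, and $\E\log(1+Z)\leq C$.

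\emph{Upper bound for $g$.} We have
\[
\Cov(g(x),g(x'))-\Cov(W_k(x),W_k(x'))=q(x,x')I+O(1)
\]
with $q\geq0$ and $q(x,x)=0$. Take
\[
V_x(z)=\tau\big\langle(\log(1+e^{z_1}),\log(1+e^{z_2}))\big\rangle,\qquad\Phi(F)=\log(1+e^{F-\tau m}).
\]
For $x\neq x'$ the trace of $\partial_x\partial_{x'}f$ is $-(\Phi')^2p_xp_{x'}\nabla V_x\cdot\nabla V_{x'}\leq0$. So \eqref{eq: gibbs} and \eqref{eq: interp} give $\E f(g)\leq\E f(W_k)+C$, which is bounded since $V_x(z)\leq\tau|z|+C$. On the positive quadrant $V_x(z)\geq\tau|z|$. Reflecting the components of $g$ and adding the four estimates, we bound the expectation of the positive part in the proposition.

\emph{Lower bound.} By \eqref{eq: interp} with $V_x=\tau\langle\cdot\rangle$ and $\Phi(F)=\log(1+e^{\tau m-F})$, it suffices to show $\E(m-\max|g|)_+\leq C$ for one admissible field. As in \cite{BZ}, take $g=g_k$, where $g_t=\xi_1+\dots+\xi_t$ has independent layers, and $\xi_j(x)$ is the normalized sum of independent standard planar Gaussians attached to the sites of $x+[0,2^{k-j})^2$. Layer $j$ has covariance $\prod_{i=1,2}(1-2^{j-k}|x_i-x'_i|)_+I$, so $g$ is admissible. For $x\in[0,N/2)^2$ and a large constant $C'$, let
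\[
A_x=\{|g_j(x)|\leq\beta j+C'-\varphi_j/2\ \ \forall j\leq k,\quad|g_k(x)|\geq m\}.
\]

We claim that $\P(A_x)\geq c4^{-k}$. In \eqref{eq: B2}, with $t=k$, we may also require $S_j\geq-j-C_0$ for all $j$, if $C_0$ is large. Indeed, the discarded probability is at most $Ce^{-C_0/2}k^{-3/2}$: use the Markov property and \eqref{eq: B1} for $j\leq k/2$, and the Gaussian tail for $j>k/2$. After tilting, for any unit vector $e$ we have, with probability at least $c4^{-k}k^{-1/2}$,
\[
-C_0\leq e\cdot g_j(x)\leq\beta j+1-\varphi_j\quad\forall j\leq k,\qquad e\cdot g_k(x)\geq m .
\]
Independently, with probability at least $1/2$, $(e^\perp\cdot g_j(x))^2\leq j(C+\varphi_j/4)$ for all $j$. Together these imply $A_x$: apply $\sqrt{w^2+s}\leq w+s/(2w)$ with $w=\beta j+C_0-\varphi_j\geq0.4j$. They also force the direction of $g_k(x)$ to be within $C/\sqrt k$ of $e$. So $c\sqrt k$ choices of $e$ give disjoint events, and the claim follows.

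Suppose that $2^{k-t-1}\leq|x-x'|_\infty<2^{k-t}$. Given the first $t$ layers, $A_x$ and $A_{x'}$ are independent, and the conditional probability of $A_{x'}$ is at most
\begin{equation}\label{eq: second}
C4^{t-k}(1+\varphi_t^3)e^{-\varphi_t/2}.
\end{equation}
For $t>k/2$, this holds because the planar Gaussian $g_k(x')-g_t(x')$ must have norm at least $\beta(k-t)+\varphi_t/2-C'$. For $t\leq k/2$, one of $C\sqrt k$ directions must satisfy $e\cdot g_j(x')\leq\beta j+C'$ for $j\geq t$ and $e\cdot g_k(x')\geq m-1$. This walk starts at a depth $D\geq\varphi_t/2$ below its barrier. Tilting and \eqref{eq: B1} bound its probability by $C4^{t-k}k^{-1/2}(1+D)e^{-\beta D}$, which gives \eqref{eq: second}.

There are at most $C4^{k-t}$ such $x'$, so $\sum_{x'}\P(A_x\cap A_{x'})\leq C\P(A_x)$. By Cauchy--Schwarz, some $A_x$ occurs with probability at least $c$.

Finally, let $1\leq l<k$. Apply this to $g_k-g_l$ on $4^l$ squares of side $2^{k-l-1}$, spaced with period $2^{k-l}$. These fields are independent of each other and of $g_l$. Except with probability $(1-c)^{4^l}$, there is a site where $|g_k-g_l|\geq m_{k-l}\geq m-2l$. At the first such site, $|g_l|>l$ has probability $e^{-l/2}$. Hence $\P(\max|g|<m-3l)\leq Ce^{-l/2}$. This is trivial for $l\geq k$, and summing over $l$ finishes the proof.
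\end{proof}

\section{Gradient estimate}\label{sec: gradient}
This section is deterministic. The first lemma is a local form of the monotonicity estimate in \cite[Theorem 5.1]{KW}.

\begin{lemma}\label{lem: mono}
For any $x,b\in\R^d$ and $\rho>0$,
\begin{align}
\sup_{B_\rho(x)}|\partial u-b|&\leq C\rho+C\rho^{-d}\int_{B_{2\rho}(x)}|\nabla u-b|,\label{eq: mono1}\\
\diam\partial\psi(B_\rho(x))&\leq C\rho^{1-d}\Delta\psi(B_{2\rho}(x)).\label{eq: mono2}
\end{align}
\end{lemma}
\begin{proof}
Let $f$ be convex, $x'\in B_\rho(x)$ and $p\in\partial f(x')$. Then $\nabla f(z)\cdot(z-x')\geq p\cdot(z-x')$. So $|\nabla f|\geq|p|/2$ on the cone with vertex $x'$, axis $p$ and half-angle $\pi/3$, and therefore $|p|\leq C\rho^{-d}\int_{B_{2\rho}(x)}|\nabla f|$. Taking $f(z)=\psi(z)-(x+b)\cdot z$ gives \eqref{eq: mono1}. For \eqref{eq: mono2}, subtract the mean of $\nabla\psi$ instead, and use Poincar\'e's inequality and $|D^2\psi|\leq\Delta\psi$.
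\end{proof}

Let $b(x,\rho)$ be the mean of $\nabla u$ on $B_\rho(x)$, and let $E(x,\rho)$ be the root mean square of $\nabla u-b(x,\rho)$ there. The next lemma holds for any convex $\psi$ on $\R^d$ and any measure $\gamma$ on the graph of $\partial\psi$, with marginals $\mu,\nu$.

\begin{lemma}\label{lem: step}
There are $\theta,\varepsilon\in(0,1/20)$ with the following property. If $\mu$ is $\delta$-uniform on $B_\rho(x)$, $\nu$ is $\delta$-uniform on $B_\rho(x+b(x,\rho))$, and $E(x,\rho)\leq\varepsilon\rho$, then
\[
E(x,\theta\rho)\leq\theta^{1/2}E(x,\rho)+C\delta .
\]
\end{lemma}
\begin{proof}
After scaling and translating the two variables, $x=0$, $\rho=1$, $b(0,1)=0$ and $\int_{B_1}u=0$. Put $E=E(0,1)$. If $\delta\geq\varepsilon E$, the conclusion follows from $E(0,\theta)\leq\theta^{-d/2}E$. It thus suffices to prove that, along any sequence of data with $E\to0$ and $\delta/E\to0$,
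\begin{equation}\label{eq: goal}
\limsup E(0,\theta)/E\leq C\theta,
\end{equation}
with $C$ independent of $\theta<1/20$. Passing to a subsequence, $u/E\to\bar u$ weakly in $H^1(B_1)$ and strongly in $L^2(B_1)$.

\emph{The displacement is small.} By \eqref{eq: mono1} with radius $E^{2/(d+2)}$, $\partial u\to0$ uniformly on $B_{3/4}$. Hence also $u\to0$ uniformly there. With radius $\delta$, it shows that $x\mapsto\sup_{B_\delta(x)}|\partial u|$ has norm at most $CE$ in $L^2(B_{3/4})$. By \eqref{eq: sampling},
\begin{equation}\label{eq: energy}
\int_{B_{2/3}\times\R^d}|v|^2\,d\gamma\leq CE^2 .
\end{equation}
Eventually no pair in the graph has $|y|\leq0.6$ and $|x|\geq2/3$. Otherwise take $x'$ on the segment $[y,x]$ with $|x'|=0.65$; monotonicity between $x$ and $x'$ gives $|x'-y|\leq|\partial u(x')|=o(1)$, which is absurd.

\emph{The limit is harmonic.} Let $\zeta\in C_c^\infty(B_{1/2})$. Uniformity gives $\int(\zeta(y)-\zeta(x))\,d\gamma=O(\delta)$, so by \eqref{eq: energy},
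\[
\int\nabla\zeta(x)\cdot v\,d\gamma=O(\delta+E^2)=o(E).
\]
Put $w=\eta_\delta*\nabla u$ and $\omega(x)=\delta+\diam\partial\psi(B_{2\delta}(x))$. On $B_\delta(x)$ we have $|\partial u-w|+\delta|\nabla w|\leq C\omega(x)$. By \eqref{eq: mono2},
\[
\int_{B_{0.6}}\omega\leq C\delta\big(1+\Delta\psi(B_{2/3})\big)\leq C\delta.
\]
Hence, by \eqref{eq: sampling} and uniformity, the four integrals
\[
\int\nabla\zeta\cdot v\,d\gamma,\quad\int\nabla\zeta\cdot w\,d\mu,\quad\int\nabla\zeta\cdot w\,dx,\quad\int\nabla\zeta\cdot\nabla u\,dx
\]
differ by $O(\delta)$. So $\bar u$ is harmonic in $B_{1/2}$, and its tangent affine function $P$ at $0$ satisfies $|\bar u-P|\leq C\theta^2$ on $B_{5\theta}$.

\emph{A Caccioppoli inequality.} Put $f=u-EP$, $v'=v-E\nabla P$ and $y'=x+v'$. On the support of $\gamma$, $y'$ is a subgradient of the convex function $f+|\cdot|^2/2$ at $x$, so $f(y')-f(x)\geq|v'|^2/2$. Let $\chi$ be a cutoff equal to one on $B_{2\theta}$ and supported in $B_{3\theta}$. Then
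\[
\frac12\int\chi^2(x)|v'|^2d\gamma\leq\int\big[(\chi^2f)(y')-(\chi^2f)(x)\big]d\gamma-\int f(y')\big[\chi^2(y')-\chi^2(x)\big]d\gamma .
\]
The first integral on the right is $O(\delta E)=o(E^2)$ by uniformity. In the second, the bracket is bounded by $C\theta^{-1}\chi(x)|v'|+C\theta^{-2}|v'|^2$. The quadratic part contributes $o(E^2)$, since $f\to0$ uniformly. By Young's inequality and \eqref{eq: sampling} for $\nu$,
\begin{equation}\label{eq: cacc}
\int_{B_{2\theta}\times\R^d}|v'|^2\,d\gamma\leq\frac C{\theta^2}\int_{B_{5\theta}}f^2+o(E^2)\leq C\theta^{d+2}E^2+o(E^2).
\end{equation}

To return to Lebesgue measure, let $z\in B_\theta$, $p=\nabla f(z)\neq0$ and $\rho'=C\delta$. By \eqref{eq: mass}, the ball $B_{\rho'}(z+4\rho'p/|p|)$ has $\mu$-mass at least $c\delta^d$. For $x$ in this ball, monotonicity gives $(v'-p)\cdot(x-z)\geq-|x-z|^2$, hence $|v'|\geq|p|/2-5\rho'$. Thus
\[
|\nabla f(z)|^2\leq C\delta^2+C\delta^{-d}\int_{B_{5\rho'}(z)\times\R^d}|v'|^2\,d\gamma .
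\]
Integrating over $B_\theta$ and using \eqref{eq: cacc} proves \eqref{eq: goal}.
\end{proof}

\begin{prop}\label{prop: osc}
Let $\mu$ be $r$-regular at $x_0$ and $\nu$ be $r$-regular at $y_0$. If $R\geq r$ and $\partial\psi(B_R(x_0))$ meets $B_R(y_0)$, then
\[
\diam\partial u(B_R(x_0))\leq Cr(R/r)^{a/2}.
\]
\end{prop}
\begin{proof}
We may assume that $R/r$ is large. We first show, for a large constant $C'$, that $E(x_0,\rho)\leq C'\delta(\rho)$ for all $\rho=2R\theta^{-j}$, $j\geq0$. This is true for large $j$, because $\nabla u$ is bounded. Suppose it holds for $\rho$. Then $E(x_0,\rho)\leq\varepsilon\rho$, as $R/r$ is large. By \eqref{eq: mono1} and the hypothesis, $B_\rho(x_0+b(x_0,\rho))\subset B_{C\rho}(y_0)$, with $C$ independent of $C'$. Lemmas~\ref{lem: uniform} and~\ref{lem: step} now give
\[
E(x_0,\theta\rho)\leq(\theta^{1/2}C'+C)\delta(\rho)\leq C'\theta^{a/3}\delta(\rho)=C'\delta(\theta\rho),
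\]
which completes the induction.

Using \eqref{eq: mono1} again, $\partial\psi(B_{2R}(x_0))\subset B_{CR}(y_0)$. So the uniformity hypotheses of Lemma~\ref{lem: step} hold for all $x\in B_R(x_0)$ and $\rho\leq R$, with the single value $\delta=\delta(CR)$. Also,
\[
E(x,R)+|b(x,R)-b(x_0,2R)|\leq C\delta.
\]
Iterating the lemma, $E(x,\rho)\leq C''\delta$ for $\rho=R,\theta R,\dots$, down to and including the first radius below $C''\delta/\varepsilon$. Consecutive means $b(x,\rho)$ differ by at most $C\delta$. At the last radius, $|\partial u(x)-b(x,\rho)|\leq C\delta$ by \eqref{eq: mono1}. Hence
\[
|\partial u(x)-b(x_0,2R)|\leq C\delta\log(2R/r)\leq Cr(R/r)^{a/2}.\qedhere
\]
\end{proof}

\section{Nonpinning}\label{sec: pin}
Fix $x_0,y_0\in\R^d$ and $r\in\Rad$, and put $b=y_0-x_0$. For each $R\in\Rad$ such that $s=(R/r)^a$ exceeds a large constant $s_0$, set
\[
\lambda=rs,\qquad t=r/s .
\]
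Let $\rho,\sigma,\ell$ be the largest dyadic lengths not exceeding $rs^6$, $rs^8$ and $rs^{38}=R/s^2$ respectively. Let $\mathcal Q_R$ be the family of dyadic cubes of side $\ell$ meeting $B_{dR}(x_0)$. We choose $s_0$ so that $\lambda\leq\rho\leq\sigma\leq\ell\leq L/4$, the concentric triple $3Q$ of each $Q\in\mathcal Q_R$ lies in $B_{2dR}(x_0)$, and $r$-regularity of $\mu$ at $x_0$ implies
\begin{equation}\label{eq: Qcount}
\big|\mu(Q)-|Q|\big|\leq s^{-2}|Q| .
\end{equation}

\begin{defin}\label{def: good}
A cube $Q\in\mathcal Q_R$ is \emph{flat} if $|\partial u-b|\leq\lambda$ on $3Q$. It is \emph{pinned} if it is flat and
\[
\left|\int_{Q\times\R^d}(v-b)\,d\gamma-\int_Q(\nabla u-b)\,dx\right|>C_2t|Q|,
\]
with $C_2$ fixed in the next lemma. The pair $(x_0,y_0)$ is \emph{$r$-good} if $\mu$ is $r$-regular at $x_0$, $\nu$ is $r$-regular at $y_0$, and no cube in any $\mathcal Q_R$ is pinned.
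\end{defin}

For a dyadic cube $Q$ of side at most $L$, let $\F_Q$ be the $\sigma$-algebra generated by $\nu$, the set of indices $i$ with $X_i\in Q$, and the positions of the other $X_i$. Given $\F_Q$, the points in $Q$ are independent and uniform.

\begin{lemma}\label{lem: pin}
If $C_2$ is large enough, then on the event \eqref{eq: Qcount},
\[
\P(Q\text{ is pinned}\mid\F_Q)\leq Cs^Ce^{-cr^ds}.
\]
\end{lemma}
\begin{proof}
Let $X=(X_i)$ list the $N=\mu(Q)\leq2|Q|$ points in $Q$; all other data are fixed. Let $\mathcal C(X)$ be the optimal cost on $\T$ for $\frac12\dist^2$, plus $b\cdot\sum X_i$. Put $\tilde u=u-b\cdot x$, and let $\tilde v_i$ be the mean of $v-b$ over the mass leaving $X_i$. For any other positions $X'$,
\begin{equation}\label{eq: two}
\begin{split}
\mathcal C(X')-\mathcal C(X)&\geq-\sum\big(\tilde u(X_i')-\tilde u(X_i)\big),\\
\mathcal C(X')-\mathcal C(X)&\leq\sum\big(-\tilde v_i\cdot(X_i'-X_i)+\tfrac12|X_i'-X_i|^2\big).
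\end{split}
\end{equation}
The first inequality comes from keeping the dual pair \eqref{eq: dual}, and the second from keeping the assignment.

Let $e$ be a coordinate vector or its negative. Cut $Q$, perpendicularly to $e$, into strips of width $\sigma$. Call the first part of each strip in the direction $e$, of width $t$, its \emph{slab}. Condition further on the strip containing each point and on its coordinates orthogonal to $e$. Then $X$ is uniform on a product $\Omega$ of $N$ segments of length $\sigma$. Define
\[
X_i^+=X_i+te,\qquad X_i^*=\begin{cases}X_i+\sigma e&\text{if $X_i$ is in a slab,}\\X_i&\text{otherwise.}\end{cases}
\]
Both $X^+$ and $X^*$ are uniform on the translate $\Omega^+$ of $\Omega$ by $(te,\dots,te)$.

Let $\mathcal A\subset\Omega$ be the set of configurations of distinct points for which $Q$ is flat. We may assume it is nonempty. On $\Omega^+$ define
\[
U(X')=\inf_{X\in\mathcal A}\Big\{\mathcal C(X)-t\sum\tilde v_i(X)\cdot e+\tfrac12Nt^2+3\sigma\sum|X_i'-X_i^+|\Big\}.
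\]
Since $|\tilde v_i|$, $t$ and $|X'_i-X_i^+|$ are at most $\sigma$, the upper bound in \eqref{eq: two} gives $U\geq\mathcal C$. For $X\in\mathcal A$, estimate $U(X^+)$ from above by its definition, and $U(X^*)\geq\mathcal C(X^*)$ from below by \eqref{eq: two}. With $f(x)=\tilde u(x+\sigma e)-\tilde u(x)$, this gives
\begin{equation}\label{eq: compare}
t\sum\tilde v_i\cdot e\leq\int_{\text{slabs}}f\,d\mu+t^2|Q|+U(X^*)-U(X^+).
\end{equation}

Changing one point changes $U$ by at most $3\sigma^2$. The bounded differences inequality \cite{McD} therefore gives $\P(|U-\E U|>z)\leq2\exp(-2z^2/(9N\sigma^4))$ on $\Omega^+$. Since $X^*$ and $X^+$ have the same law, $U(X^*)-U(X^+)\leq t^2|Q|$ except with probability
\[
4\exp(-c|Q|t^4/\sigma^4)\leq4\exp(-cr^ds^{38d-36}).
\]

Next, cut the slabs into boxes of width $t$ and other sides $\rho$. By \eqref{eq: Qcount} and Chernoff's inequality given $\F_Q$, the $\mu$-mass of every box is within a factor $1\pm2s^{-2}$ of its volume, except with probability
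\[
Cs^C\exp(-cs^{-4}t\rho^{d-1})\leq Cs^Ce^{-cr^ds}.
\]
If $Q$ is flat, then $|f|\leq\lambda\sigma$ and $|\nabla f|\leq2\lambda$ on $Q$. So, outside this exceptional event,
\[
\left|\int_{\text{slabs}}f\,(d\mu-dx)\right|\leq C\frac t\sigma|Q|\,(s^{-2}\lambda\sigma+\lambda\rho)\leq Ct^2|Q| .
\]
Finally,
\[
\int_{\text{slabs}}f\,dx=\int_0^t\!\int_{Q+t'e}\partial_e\tilde u\,dx\,dt'=t\int_Q\partial_e\tilde u\,dx+O(t^2\lambda\ell^{d-1}).
\]
Thus \eqref{eq: compare} becomes $\sum\tilde v_i\cdot e\leq\int_Q\partial_e\tilde u+Ct|Q|$. The $2d$ choices of $e$ together prove the lemma.
\end{proof}

\section{Linearization}\label{sec: lin}
\begin{prop}\label{prop: lin}
Let $(x_0,y_0)$ be $r$-good. If $|\bar x-x_0|\leq C_1r$ and $\bar y\in\partial\psi(\bar x)$, then
\[
\big|\bar y-x_0-h_r^\mu(x_0)+h_r^\nu(y_0)\big|\leq Cr+\tfrac12|\bar y-y_0| .
\]
\end{prop}
\begin{proof}
Put $b=y_0-x_0$ and $q=1+|\bar y-y_0|/r$. Define $R_1$ by $(R_1/r)^a=C_3q$, with $C_3$ large. Proposition~\ref{prop: osc} applies at every radius $R\geq R_1$, and $|\bar y-\bar x-b|\leq C_1rq$. Hence for all real $R\geq R_1$, on $B_{2dR}(x_0)$,
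\begin{equation}\label{eq: flat}
|\partial u-(\bar y-\bar x)|\leq Cr(R/r)^{a/2},\qquad|\partial u-b|\leq r(R/r)^a .
\end{equation}
In particular, $|\partial u(x)-b|\leq|x-x_0|/2$ when $|x-x_0|\geq R_1$.

For $R\in\Rad$ with $R\geq r$, put $\zeta_R=k_R(x_0-\cdot)$ and
\[
J_R=\int\big(\zeta_R(x)-\zeta_R(y-b)\big)\,d\gamma+\int\nabla\zeta_R\,(\nabla u-b)\,dx .
\]
Since $u$ is periodic, $K_r*\Delta u=\eta_r*\nabla u$. Therefore
\begin{equation}\label{eq: sum}
\sum_RJ_R=h_r^\mu(x_0)-h_r^\nu(y_0)-\eta_r*\nabla u(x_0).
\end{equation}

Let $R\geq R_1$, and use the parameters of Section~\ref{sec: pin}. Only pairs with $x\in B_{2dR}(x_0)$ contribute to $J_R$, and they have mass at most $CR^d$. By \eqref{eq: pieces}, \eqref{eq: flat} and Taylor's formula,
\[
J_R=-\int\nabla\zeta_R(x)\,(v-b)\,d\gamma+\int\nabla\zeta_R\,(\nabla u-b)\,dx+O(\lambda^2/R).
\]
Freezing $\nabla\zeta_R$ on each cube of $\mathcal Q_R$ costs $O(\lambda\ell/R)$. These cubes are flat and not pinned, so
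\[
|J_R|\leq C\left(\lambda^2/R+\lambda\ell/R+t\right)\leq Cr(R/r)^{-a}.
\]
The sum of these terms is at most $Cr$.

For $R<R_1$, the first integral in the definition of $J_R$ is $O(\delta(R))$ by Lemma~\ref{lem: uniform}. In the second we may replace $b$ by $\bar y-\bar x$, so it is $O(r\sqrt q)$ by \eqref{eq: flat} at radius $R_1$. There are at most $C\log(2q)$ such terms. Similarly, $\eta_r*\nabla u(x_0)=\bar y-x_0+O(r\sqrt q)$. By \eqref{eq: sum}, the quantity to be estimated is at most $Cr\sqrt q\log(2q)\leq Cr+r(q-1)/2$.
\end{proof}

We need good pairs to be likely even when they are selected for having an extreme field. For $d=2$, a \emph{weight} is a positive function $p$ of $(h^\mu,h^\nu)\in C(\T;\R^2)^2$ whose logarithm is Lipschitz for the supremum norm. Constants may depend on a bound for this Lipschitz constant. For $d\geq3$ we use only the weight $p=1$. Write $\E^pV=\E[pV]/\E p$, and $\P^p$ for the corresponding probability.

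\begin{lemma}\label{lem: tilt}
Let $Q$ be a dyadic cube of side $\ell\in\Rad$, and let $V\geq0$ vanish unless $\mu(Q)\leq2|Q|$. For every weight $p$,
\[
\E^pV\leq C\ell^C\,\big\|\E[V^2\mid\F_Q]\big\|_{L^\infty}^{1/2}.
\]
If $\kappa=2$, the same holds with $\mu$ and $\nu$ exchanged.
\end{lemma}
\begin{proof}
Only $d=2$ needs proof. Work on the event $\mu(Q)\leq2|Q|$, and let $\xi=h^\mu-\E[h^\mu\mid\F_Q]$. Given $\F_Q$, $\xi(x)$ is a sum of independent, centered, bounded terms. Their total variance is at most $2\int_Q|K(x-z)|^2dz\leq C\log(2\ell)$. So for each fixed $A$, $\E[e^{A|\xi(x)|}\mid\F_Q]\leq C\ell^C$.

By \eqref{eq: kernel}, $|\nabla\xi|\leq C\ell^2$ everywhere, and $|\xi(x)|\leq C$ if the distance on $\T$ from $x$ to $Q$ is at least $\ell^{3/2}$. A net of $C\ell^7$ points therefore gives $\E[e^{A\|\xi\|_\infty}\mid\F_Q]\leq C\ell^C$. Comparing $p$ with its value at $(\E[h^\mu\mid\F_Q],h^\nu)$, and using Jensen's inequality for the lower bound, we get
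\[
\E[p^2\mid\F_Q]^{1/2}\leq C\ell^C\,\E[p\mid\F_Q].
\]
The conditional Cauchy--Schwarz inequality concludes the proof.
\end{proof}

Every pair $(x_0,y_0)$ is $L$-good. Let $r_*$ be the least $r\in\Rad$ for which it is $r$-good, and put
\begin{equation}\label{eq: err}
\mathcal E(x_0,y_0)=r_*+|h^\mu-h^\mu_{r_*}|(x_0)+|h^\nu-h^\nu_{r_*}|(y_0).
\end{equation}

\begin{prop}\label{prop: good}
For all $x_0,y_0$, all $r\in\Rad$ and every weight $p$,
\begin{equation}\label{eq: tail}
\P^p\big((x_0,y_0)\text{ is not $r$-good}\big)\leq Ce^{-cr^d}.
\end{equation}
If $d=2$, then $\E^pe^{A\mathcal E(x_0,y_0)}\leq C(A)$ for every $A>0$.
\end{prop}
\begin{proof}
The parent $Q'$ of a large cube $Q$ is large, because $\delta_{Q'}\leq2^{a/6}\delta_Q$. Cubes of side at least $L$ satisfy \eqref{eq: count}. So if $\mu$ is not $r$-regular at $x_0$, some large $Q$ violates \eqref{eq: count} while its parent satisfies it. When the parent does, $\mu(Q')\leq2|Q'|$, and given $\F_{Q'}$ the variable $\mu(Q)$ is binomial, with mean within $2^{a/6-1}\delta_Q\ell^{d-1}$ of $|Q|$. By Hoeffding's inequality, the conditional probability of a violation is at most
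\[
2\exp(-c\delta_Q^2\ell^{d-2})\leq2\exp(-c\delta_Q^d).
\]
At most $C2^{jd}$ large cubes have $\ell+\dist(x_0,Q)\in[2^jr,2^{j+1}r)$. By Lemma~\ref{lem: tilt}, regularity fails with $\P^p$-probability at most
\[
C\sum_{j\geq0}(2^jr)^C\exp(-cr^d2^{jda/6})\leq Ce^{-cr^d}.
\]
The same holds for $\nu$, trivially so if $\kappa=1$. By Lemmas~\ref{lem: pin} and~\ref{lem: tilt}, the $\P^p$-probability that $\mu$ is regular and some cube is pinned is at most $C\sum_j(2^jr)^C\exp(-cr^d2^{ja})$. This proves \eqref{eq: tail}.

Now let $d=2$. By \eqref{eq: pieces},
\[
|h^\mu-h^\mu_r|(x_0)\leq C\int_{B_r(x_0)}(1+|z-x_0|)^{-1}d\mu(z).
\]
Cover this ball by at most nine dyadic cubes $Q$ of side $\min(2r,L)$ which meet it. If $\mu$ is $r$-regular at $x_0$, each has $\mu(Q)\leq2|Q|$. On the latter event, the part of the integral over $Q$ has conditional exponential moments at most $e^{Cr}$ given $\F_Q$, since the integrand is bounded and has integral $O(r)$. The same applies to $\nu$. Lemma~\ref{lem: tilt}, H\"older's inequality and \eqref{eq: tail} at radius $r/2$ (when $r>r_0$) now give
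\[
\E^p[e^{A\mathcal E};\,r_*=r]\leq Ce^{Cr-cr^2},
\]
which is summable over $r\in\Rad$.
\end{proof}

\section{Comparison with the Gaussian field}\label{sec: comp}
In this section $d=2$, and $m=\sqrt{\kappa/4\pi}\,(\log n-\frac12\log\log n)$. Proposition~\ref{prop: lin} says that a displacement $b$ at $x$ approximately solves $b=h^\mu(x)-h^\nu(x+b)$. We build this equation into the partition function as a penalty. For $i=(x,b)$, with $x\in\Lambda=r_0\Z^2\cap[0,L)^2$ and $b\in\Z^2$, put $G_i=h^\mu(x)-h^\nu(x+b)$ and
\begin{equation}\label{eq: F}
H_i=|b|-3\langle b-G_i\rangle,\qquad F_\tau=\log\sum_ie^{\tau H_i},\qquad p_i=e^{\tau H_i-F_\tau}.
\end{equation}
By \eqref{eq: gibbs}, each $p_i$ is a weight, with a Lipschitz constant depending only on $\tau$. Since $H_i\leq-2|b|+3\sup_j|G_j|$, the formulas \eqref{eq: gibbs} and \eqref{eq: interp} extend to this countable index set by truncation and dominated convergence.

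\begin{prop}\label{prop: free}
For each fixed $\tau\geq10$, $\E|F_\tau-\tau m|\leq C$.
\end{prop}
\begin{proof}
Let $f=\langle F_\tau-\tau m\rangle$. Let $g^\mu,g^\nu$ be independent centered Gaussian fields with covariance $\Gamma$, except that $g^\nu=0$ if $\kappa=1$.

\emph{Replacing $h$ by $g$.} Replace the summands $K(\cdot-X_j)$, and $K(\cdot-Y_j)$ if $\kappa=2$, one at a time by independent copies of $g^\mu/\sqrt n$. These have the same mean and covariance. Expand $f$ around the field from which the current summand $\xi$ is absent. The expectations of the terms up to order two agree. By \eqref{eq: gibbs}, the remainder has expectation at most
\[
C\,\E\sum_ip_i|\xi_i|^3e^{C\|\xi\|_\infty},
\]
where $p_i$ is now independent of $\xi$, and $\xi_i$ is $\xi(x)$ or $\xi(x+b)$. For an original summand this is at most $Cn^{-1}\int_\T|K|^3\leq C/n$. For a Gaussian summand it is at most $C(\log n/n)^{3/2}$. Here we used $\E e^{C\|g^\mu\|_\infty/\sqrt n}\leq C$, which follows from Gaussian concentration and the bound $\E\|g^\mu\|_\infty^6\leq Cn\log^3n$ given by Morrey's inequality. The total change in $\E f$ is $O(1)$.

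\emph{Removing the shift.} This step is needed only if $\kappa=2$. For $s\in[0,1]$ put $y=x+sb$ and $G_i^s=g^\mu(x)-g^\nu(y)$. Define $H_i$ and $p_i$ from $G^s$, and let $S_i=|b-G_i^s|$. The covariance of $G^s_i$ and $G^s_{i'}$ is $\Gamma(x-x')+\Gamma(y-y')$, which does not depend on $s$ when $i=i'$. By \eqref{eq: cov}, \eqref{eq: gibbs} and \eqref{eq: interp},
\begin{equation}\label{eq: shift}
\left|\frac d{ds}\E f(G^s)\right|\leq C\,\E\sum_{i,i'}p_ip_{i'}\frac{|b-b'|}{(1+|y-y'|)^{1/2}} .
\end{equation}
Here and in the rest of this step, distances between positions are taken on $\T$. Put
\[
T^\mu(x)=\sup_{z\in\T}\frac{|g^\mu(z)-g^\mu(x)|}{(1+|z-x|)^{1/2}},
\]
define $T^\nu$ likewise, and let $T_i=T^\mu(x)+T^\nu(y)$. Since $|x-x'|\leq|y-y'|+|b-b'|$,
\[
|b-b'|\leq S_i+S_{i'}+T_i(1+|y-y'|)^{1/2}+T_i|b-b'|^{1/2}.
\]
So the right side of \eqref{eq: shift} is at most $C\,\E\sum_ip_i(1+T_i^2+S_i)$.

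To bound the term with $T_i$, let $\xi$ be a component of $g^\mu(z)-g^\mu(x)$ or of $\nabla g^\mu(z)$. By \eqref{eq: kernel} and \eqref{eq: cov}, both $\Var\xi$ and $\|\Cov(\xi,g^\mu(\cdot))\|_\infty$ are at most $l=C\log(2+|z-x|)$. The Cameron--Martin formula gives
\[
\E[p_ie^{\pm\xi/l}]=e^{\Var\xi/2l^2}\,\E\,p_i\big(g^\mu\pm l^{-1}\Cov(\xi,g^\mu(\cdot)),\,g^\nu\big)\leq C\,\E p_i .
\]
Hence $\E[p_i\xi^6]\leq Cl^6\,\E p_i$. Morrey's inequality on unit squares gives
\[
T^\mu(x)^6\leq C\int_\T\frac{|g^\mu(z)-g^\mu(x)|^6+|\nabla g^\mu(z)|^6}{(1+|z-x|)^3}\,dz .
\]
The same applies to $g^\nu$. Thus $\E[p_iT_i^6]\leq C\,\E p_i$, and $\E\sum_ip_iT_i^2\leq C$.

To bound the term with $S_i$, it now suffices to consider the indices with $S_i\geq C(1+T_i^2)$, for a large $C$. Let $b'\in\Z^2$ be nearest to $G_i^s$, and $i'=(x,b')$. Then $|b'-b|\leq S_i+1$ and $S_{i'}\leq1+T_i(2+S_i)^{1/2}$, so $H_{i'}\geq H_i+S_i$. Therefore
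\[
p_iS_i\leq p_{i'}S_ie^{-\tau S_i}\leq Cp_{i'}e^{-|b-b'|},
\]
and the sum over these indices is at most $C$. We conclude that \eqref{eq: shift} is bounded uniformly in $s$.

\emph{The unshifted field.} At $s=0$ we have $G^0_i=g(x)$, where $g=g^\mu-g^\nu$. Summing over $b$ gives $F_\tau=\log\sum_{x\in\Lambda}e^{\tau|g(x)|}+O(1)$. Let $\alpha=(\kappa\log2/4\pi)^{1/2}$. By \eqref{eq: cov}, Proposition~\ref{prop: gauss} applies to $g/\alpha$, with $2^k=L/r_0$ and $\tau\alpha\geq2$ in place of $\tau$. Finally,
\[
\alpha m_k=\sqrt{\kappa/4\pi}\,\big(2k\log2-\tfrac12\log k\big)=m+O(1).\qedhere
\]
\end{proof}

\section{Proofs of the main theorems}\label{sec: proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
For $i=(x,b)$, let $\mathcal E_i=\mathcal E(x,x+b)\geq1$ be as in \eqref{eq: err}, with the corresponding radius $r_*$. By Proposition~\ref{prop: lin}, every $(\bar x,\bar y)$ in the support of $\gamma$ with $|\bar x-x|\leq C_1r_*$ satisfies
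\begin{equation}\label{eq: link}
|\bar y-x-G_i|\leq C\mathcal E_i+\tfrac12|\bar y-x-b| .
\end{equation}
By Lemma~\ref{lem: uniform}, such a pair exists for every $i$. It follows that $|\bar y-x-b|\leq2|b-G_i|+C\mathcal E_i$, and hence
\[
H_i\leq M+C\mathcal E_i\qquad\text{for every }i.
\]
Conversely, let $(\bar x,\bar y)$ be a longest edge. After translating it by a period, we can choose $i$ with $|\bar x-x|\leq2$ and $|\bar y-x-b|\leq1$. Then \eqref{eq: link} gives $|b-G_i|\leq C\mathcal E_i$, so
\[
M\leq H_i+C\mathcal E_i\qquad\text{for some }i.
\]

Take $\tau=10$ and $\Xi=\log\sum_ip_ie^{C\tau\mathcal E_i}\geq0$. Since $F_{2\tau}-F_\tau=\log\sum_ip_ie^{\tau H_i}$, the last two displays give
\[
F_{2\tau}-F_\tau-\Xi\leq\tau M\leq F_\tau+\Xi .
\]
By Jensen's inequality and Proposition~\ref{prop: good}, applied to each weight $p_i$,
\[
\E\,\Xi\leq\log\sum_i\E\big[p_ie^{C\tau\mathcal E_i}\big]\leq\log\Big(C\sum_i\E p_i\Big)\leq C .
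\]
Proposition~\ref{prop: free}, at $\tau$ and $2\tau$, now yields $\E|M-m|\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main 2}]
For $d\geq3$, \eqref{eq: kernel} gives $|K_r|\leq Cr^{1-d}$ and $\int_\T|K_r|^2\leq Cr^{2-d}$. By Bernstein's inequality, $\P(|h_r^\mu(z)|>r)\leq Ce^{-cr^d}$ for each $z$, and likewise for $\nu$.

Fix $x_0$ and $C\leq t\leq\sqrt d\,L$; no edge is longer than $\sqrt d\,L$. Choose $r\in\Rad$ comparable to a small multiple of $t$. Suppose an edge $(\bar x,\bar y)$ has $|\bar x-x_0|\leq1$ and length in $(t,2t]$. Then $\bar y$ is within distance one of some $y_0$ in a fixed set of $Ct^d$ points. If $(x_0,y_0)$ were $r$-good, with $|h^\mu_r(x_0)|\leq r$ and $|h_r^\nu(y_0)|\leq r$, Proposition~\ref{prop: lin} would bound the length by $Cr<t$. By \eqref{eq: tail}, such an edge exists with probability at most $Ct^de^{-ct^d}$. Summing over $t,2t,4t,\dots$ and adjusting constants, we get for all $t>0$
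\[
\P(\text{an edge longer than $t$ starts in }B_1(x_0))\leq Ce^{-ct^d}.
\]

Cover $\T$ by $Cn$ unit balls. A union bound gives the upper estimate for $M_n$. Since $\E\,\mu(B_1(x_0))^2\leq C$, Cauchy--Schwarz bounds the expected number of $X_i$ with an edge longer than $t$ by $Cne^{-ct^d/2}$. By symmetry of the points, this is the tail estimate for $D_n$.

For the lower estimate, choose $t$ with $|B_t|=\frac14\log n$, and take $cn/\log n$ disjoint balls of radius $t$. Each contains no $X_i$ with probability at least $cn^{-1/4}$, and these events are pairwise negatively correlated. By Chebyshev's inequality, at least $\sqrt n$ of the balls are empty, with probability tending to one. As $\nu$ is independent of $\mu$, it charges the concentric ball of radius $t/2$ in one of them, again with probability tending to one. Every coupling then has an edge of length at least $t/2$. So
\begin{equation}\label{eq: hole}
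M_n\geq M_n^\infty\geq c(\log n/n)^{1/d},
\end{equation}
as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: main}]
For $d\geq3$, use Theorem~\ref{thm: main 2} and \eqref{eq: hole}. For $d=2$, the $W_\infty$ distance between Lebesgue measure on the unit square and the empirical measure of $n$ uniform points is at most $C(\log n)^{3/4}/\sqrt n$, with probability tending to one \cite{LS,GS}. By the triangle inequality the same bound holds for $M_n^\infty$, and Theorem~\ref{thm: main} applies.
\end{proof}

\end{document}
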